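# An ellipsoid method for geodesically convex optimization beyond constant curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Criscitiello, Martínez-Rubio and Boumal asked whether a Lipschitz geodesically convex function can be minimized deterministically with $\mathrm{poly}(d,\zeta)\log(1/\epsilon)$ subgradient queries and polynomially many operations per query. They singled out the positive definite matrices as the main case in applications. We give a positive answer for every symmetric space, including that one. For arbitrary manifolds of bounded curvature we give a deterministic algorithm whose total cost is quasi-polynomial in $d$ and $\log(1/\epsilon)$. The main tool is a polynomial bound on changes of normal coordinates, measured in the norm generated by a small convex set and independent of how thin that set is.

## 1. The problem and the results

Let $\mathcal M$ be a complete Riemannian manifold of dimension $d\ge2$ with sectional curvatures in $[-K,K]$. A set is *g-convex* if any two of its points are joined by a unique minimizing geodesic of $\mathcal M$, and this geodesic lies in the set. Balls $B(x,s)$ are closed.

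Let $D=B(x_0,r)$ be g-convex. Let $f:D\to\mathbb R$ be $M$-Lipschitz and convex along geodesics, with minimum value $f^*$. A *query* at $y\in D$ returns $f(y)$ and a subgradient, that is, a vector $g$ with
$$f(p)\ge f(y)+\langle g,\log_yp\rangle\qquad(p\in D).$$
For $\epsilon\in(0,1)$, an *$\epsilon$-solution* is a point $x\in D$ with $f(x)-f^*\le\epsilon Mr$. Put
$$\zeta=\frac{r\sqrt K}{\tanh(r\sqrt K)},\qquad \ell=\log(e/\epsilon).$$

**Open question [3].** Is there a deterministic algorithm that

- (a) finds an $\epsilon$-solution with $\mathrm{poly}(\zeta,d)\,\ell$ queries, and
- (b) uses $\mathrm{poly}(\zeta,d)$ operations per query?

The question was raised informally in [1, 11]. We work in the real-number model. An *operation* is an arithmetic operation, comparison or square root, or an evaluation of $\exp$, $\log$ or parallel transport along a geodesic. For positive definite matrices, the last three are standard matrix functions.

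### Previous results

- The subgradient method satisfies (b), but uses $O(\zeta/\epsilon^2)$ queries (Zhang and Sra [14]). This is optimal among dimension-independent bounds (Wu et al. [13], Criscitiello [2]).
- Rusciano's centerpoint method [11] satisfies (a), but no efficient implementation is known.
- In constant curvature, [3] achieves $O(\zeta d^2\ell^2)$ queries with $O(d^2)$ operations each. It uses charts that straighten all geodesics. By Beltrami's theorem these exist only in constant curvature. A later paper [10], which I know only through its citation in [13], treats hyperbolic space. I claim no novelty for that space.
- The box-constrained Newton method of [1] and the interior-point methods of Hirai, Nieuwboer and Walter [7] converge linearly on positive definite matrices. They need additional structure, such as second-order robustness or a self-concordant barrier.

To my knowledge, the question was open for positive definite matrices. For general Lipschitz g-convex functions, the known bounds on total work were polynomial in $1/\epsilon$, both there and on general manifolds.

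### New results

**Theorem 1.** Suppose that $\mathcal M$ is locally symmetric, that is, $\nabla R=0$. There is a deterministic algorithm that finds an $\epsilon$-solution with at most $\zeta\,d^{C}\ell$ queries and at most $d^C$ operations per query. Here $C$ is an absolute constant.

This settles the question for symmetric spaces of every type and rank. Examples include real and complex positive definite matrices with the affine-invariant metric, their products, and Grassmannians.

**Theorem 2.** On every $\mathcal M$ as above, there is a deterministic algorithm that finds an $\epsilon$-solution with at most
$$\zeta\,(Cd^2\ell)^{\,4+\log_3\ell}$$
queries and operations in total. Here $C$ is an absolute constant.

Theorem 2 has exactly the hypotheses of the open question. Its bound is quasi-polynomial, so the polynomial bound remains open for non-symmetric manifolds. The exponent in Theorem 1 is large, and I have not tried to optimize it.

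### Approach

The starting point is Manton's principle for lifting the Newton method to manifolds [9]. One runs an affine-invariant Euclidean method in a parametrisation that is re-centred as the iteration proceeds. What matters is a uniform second-order bound on the resulting changes of coordinates, and the relevant geometry is that of the cost function.

We apply this principle to the ellipsoid method. Bounds in the Riemannian norm are too weak for Theorem 1, because sublevel sets can be arbitrarily thin. Section 3 proves the second-order bounds in the norm defined by the sublevel set itself. Section 4 converts them into exact linear cuts. Section 5 proves Theorem 2 by nesting parametrisations at different scales, and depends only on Section 2.

## 2. Local geometry

We use standard comparison geometry [4]. The Riemannian norm is $|\cdot|$, parallel transport is $P$, and $\mathbb B$ is the Euclidean unit ball. Put
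$$\iota=10^{-5}\min(r,K^{-1/2}),\qquad\text{so that}\quad r/\iota\le10^5\zeta .$$

**Lemma 3.** The injectivity radius is at least $5\iota$ at every point $x$ within $10\iota$ of $D$.

*Proof.* Let $s=1000\iota$. Choose $z$ with $B(z,s)\subset D$ and $\operatorname{dist}(x,z)\le1.01s$. The points joined to $z$ by two minimizing geodesics are dense in its cut locus [12]. Hence the injectivity radius at $z$ is at least $s$.

By Klingenberg's lemma, it suffices to exclude a geodesic loop at $x$ of length at most $0.01s$. Such a loop and its reverse, together with $0$, give three distinct preimages of $x$ under $\exp_x$, each of norm at most $0.01s$.

On the ball of radius $5s$ in $T_x\mathcal M$, the map $\exp_x$ is a local diffeomorphism that distorts lengths by a factor at most $1.01$. Lift a shortest path from $x$ to $z$, starting at each of the three preimages. This gives three distinct preimages of $z$ of norm at most $1.04s$. Two of them are within $1.04\sqrt3\,s$ of each other.

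The segment joining these two projects to a loop at $z$ of length less than $2s$. The loop lies in the open ball of radius $s$ about $z$. Lifting radial geodesics gives a continuous section of $\exp_x$ over this ball, through the starting point of the segment. By uniqueness of lifts the segment is closed, a contradiction. ∎

Hessian comparison now gives, near $D$ and for $\operatorname{dist}(p,q)\le4\iota$,
$$\big|\operatorname{Hess}_q\tfrac12\operatorname{dist}(p,\cdot)^2-I\big|\le K\operatorname{dist}(p,q)^2. \tag{1}$$
In particular, balls of radius at most $\iota$ centred within $\iota$ of $D$ are g-convex.

Suppose that $p\in D$ and that $x,y,p$ have mutual distances at most $s\le\iota$. Integrating (1) from $x$ to $y$ gives
$$|\log_xp-\log_xy-P_{y\to x}\log_yp|\le Ks^2\operatorname{dist}(x,y). \tag{2}$$

For $y\notin D$, let $\nu(y)=-\log_yx_0/|\log_yx_0|$, using any minimizing geodesic. Then
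$$\langle\nu(y),\log_yp\rangle\le-\tfrac12\operatorname{dist}(y,D)\qquad\big(p\in D\cap B(y,\iota/2)\big). \tag{3}$$
To see this, let $\bar y$ be the point where that geodesic enters $D$. The geodesic from $\bar y$ to $p$ stays in $D$, so the first variation formula gives $\langle P\nu(y),\log_{\bar y}p\rangle\le0$. Now apply (2) to $y,\bar y,p$.

## 3. Coordinate changes in the norm of a convex set

In Sections 3 and 4, $\mathcal M$ is locally symmetric. Put $\rho=c_0\iota/d$, where $c_0\le1/100$ is a small absolute constant fixed below.

Fix $x\in D$. For small $a,b\in T_x\mathcal M$, define the change of normal coordinates
$$Z(a,b)=P_{\exp_xa\to x}\,\log_{\exp_xa}(\exp_xb).$$

Let $\Omega\subset B(x,2\rho)$ be compact and g-convex, with nonempty interior and with $x\in\Omega$. Put
$$S=\log_x\Omega,\qquad W=\operatorname{conv}(S\cup-S).$$
The set $S$ is star-shaped about $0$ but need not be convex. Write $\|\cdot\|$ for the norm with unit ball $W$ and for its operator norm. Write $\|\xi\|_*=\max_{w\in W}\langle\xi,w\rangle$ for the dual norm.

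**Proposition 4.** There is a number $L=d^{O(1)}$, depending only on $d$, with the following property. Suppose $u$ is within $\|\cdot\|$-distance $1/L$ of $S$, $w\in W$, and $0\le t\le1/L$. Then
$$\|Z(tw,u)-u\|\le Lt. \tag{4}$$
Moreover, let $y=\exp_xu$, $g\in T_y\mathcal M$ and $h=\langle g,\log_y(\cdot)\rangle$. Then
$$|h(\exp_xtw)-h(x)-t\langle\nabla h(x),w\rangle|\le Lt^2\|\nabla h(x)\|_*. \tag{5}$$

The rest of this section proves the proposition.

### 3.1 Standard formulas

By Lemma 3 we may pass to the universal cover, which is a symmetric space. We use the following facts [6]. The Lie algebra of its isometry group splits as $\mathfrak g=\mathfrak k\oplus\mathfrak p$, with $\mathfrak p=T_x\mathcal M$. We have $\exp_xa=e^ax$, the differential of $e^a$ at $x$ is parallel transport, and $R(a,b)c=-[[a,b],c]$. Near the origin,
$$Z(a,b)=\tfrac12\log(e^{-a}e^{2b}e^{-a}). \tag{6}$$

Put $N_v=R(\cdot,v)v$ and $H(z)=\sqrt z\cot\sqrt z=1-z/3-\cdots$. The Jacobi equation has constant coefficients in a parallel frame. Solving it gives
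$$\frac d{dt}Z(tw,u)=-H(N_{Z(tw,u)})\,w. \tag{7}$$

Let $N_{a,b}=N_{a+b}-N_a-N_b=\frac12(N_{a+b}-N_{a-b})$. The Bianchi identity gives
$$3R(w,a)b=N_{a,b}w-N_{w,b}a. \tag{8}$$
In particular, $|R(a,b)c|\le2K|a||b||c|$.

### 3.2 Curvature is bounded in the norm of the set

Totally geodesic submanifolds correspond to subspaces closed under $R$ [6]. The next lemma is a quantitative analogue for convex sets.

**Lemma 5.** There is an integer $L_0\ge2$, depending only on $d$ and of size $d^{O(1)}$, such that
$$\|R(a,b)c\|\le L_0\|a\|\|b\|\|c\|\quad(a,b,c\in\mathfrak p),\qquad \|H(N_v)-I\|\le L_0\quad(v\in S).$$

*Proof.* Let $\Lambda=\max_{a,b,c\in W}\|R(a,b)c\|$. We approximate geodesics by polynomials whose degree is logarithmic in $\Lambda$, and then bound $\Lambda$ by a power of that degree.

*Step 1: a universal Lie series.* In the chart $\log_x$, the geodesic from $\exp_xa$ to $\exp_xb$ is
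$$Q_t(a,b)=Z(-a,tZ(a,b)).$$
Through (6), regard $Q_t(w,Q_{1/2}(a,b))$ as a formal series in noncommuting letters $w,a,b$. By the Baker–Campbell–Hausdorff theorem it is a Lie series. Only odd degrees occur, because $Z(-a,-b)=-Z(a,b)$. Its part of degree $k$ is a polynomial of degree at most $k$ in $t$.

If two series without constant term have majorants $\alpha$ and $\beta$, their image under $Z$ has majorant $-\frac12\log(2-e^{2\alpha+2\beta})$. So there is an absolute constant $C_0\ge1$ such that the absolute values of the coefficients in degree $k$, summed over all words and powers of $t$, total at most $C_0^k$.

The Dynkin–Specht–Wever theorem says that replacing each word of a homogeneous Lie polynomial of degree $k$ by its nested bracket multiplies the polynomial by $k$. The same bound therefore holds for an expansion in nested brackets.

*Step 2: long brackets are small.* Choose $b_1,\dots,b_d\in W$ maximizing the absolute determinant. Every element of $W$ has coordinates in $[-1,1]$ in this basis. Consider the operators
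$$T_{ij}=\operatorname{ad}b_i\operatorname{ad}b_j|_{\mathfrak p}=R(b_j,\cdot)b_i .$$
They satisfy $\|T_{ij}\|\le\Lambda$ and $|T_{ij}|\le8K\rho^2$.

On $\mathfrak p\otimes\mathfrak p$, which has dimension $n=d^2$, put
$$\Phi=d^2\sum_{i,j}T_{ij}\otimes T_{ij}.$$
Its spectral radius is at most $64d^4K^2\rho^4\le64c_0^4$. Set $z_0=(2C_0)^4$, and fix $c_0$ so that $64c_0^4\le1/(2z_0)$.

For $a\in W$ and $\|\xi\|_*\le1$, put
$$y_j=\langle\xi\otimes\xi,\Phi^j(a\otimes a)\rangle=d^{2j}\sum_T\langle\xi,Ta\rangle^2 ,$$
where $T$ ranges over the $d^{2j}$ products of $j$ of the operators above. Then $0\le y_j\le(d^4\Lambda^2)^j$.

By Cramer's rule, $\det(I-z\Phi)\sum_jy_jz^j$ is a polynomial of degree less than $n$. It therefore equals its own truncation below degree $n$, so its absolute value at $z_0$ is at most $(3/2)^n\sum_{j<n}y_jz_0^j$. Since $|\det(I-z_0\Phi)|\ge2^{-n}$,
$$\sum_{j\ge0}y_jz_0^j\le 3^nn\,(1+z_0d^4\Lambda^2)^n=:\Big(\frac{\Gamma}{2C_0}\Big)^2 .$$

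For $a_1,\dots,a_{2j}\in W$, expansion in the basis and Cauchy–Schwarz give
$$\langle\xi,\operatorname{ad}a_1\cdots\operatorname{ad}a_{2j}\,a\rangle^2\le y_j.$$
Hence every nested bracket of $k=2j+1$ elements of $W$ has $\|\cdot\|$-norm at most $\Gamma(2C_0)^{-k}$.

*Step 3: Markov's inequality.* Fix $a,b,w\in S$ and put
$$v(\sigma)=Q_{1/2}(\sigma a,\sigma b),\qquad F(s,\sigma,t)=Q_t(sw,v(\sigma)).$$
Since $\Omega$ is g-convex, $F$ maps $[0,1]^3$ into $S$. Thus $\|F\|\le1$ there.

By Steps 1 and 2, the Taylor coefficients of $F$ of total degree $k$ in $(s,\sigma)$ have norms summing to at most $\Gamma2^{-k}$. The Taylor series converges near $[0,1]^3$, and it represents $F$ there by analyticity.

Truncate at degree $m=\max(3,\lceil\log_2\Gamma\rceil)$ in $(s,\sigma)$. The discarded coefficients have total norm at most $1$. The truncation has degree at most $m$ in each variable, and norm at most $2$ on the cube.

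Markov's inequality states that $\sup|q'|\le2m^2\sup|q|$ on $[0,1]$ for polynomials of degree at most $m$. By duality it also holds for vector-valued polynomials. Applying it once for each derivative, and restoring the discarded terms, gives
$$\|\partial_s\partial_tF(0,1,0)\|\le8m^4+1,\qquad\|\partial_\sigma^2\partial_s\partial_tF(0,0,0)\|\le32m^8. \tag{9}$$

In a parallel frame, the differential of $\exp_x$ at $sw$ is $I+O(s^2)$. Hence $\partial_tF(s,\sigma,0)=Z(sw,v(\sigma))+O(s^2)$. By (7),
$$\partial_s\partial_tF(0,\sigma,0)=-H(N_{v(\sigma)})w.$$
Taking $a=b$, the first bound in (9) gives $\|H(N_a)\|\le8m^4+1$.

In general $v(\sigma)=\sigma(a+b)/2+O(\sigma^3)$, so the second bound gives $\|N_{a+b}w\|\le192m^8$. This includes the case $b=0$. By (8), $\|R(w,a)b\|\le384m^8$ on $S^3$, and hence on $W^3$ by multilinearity.

We have shown
$$\Lambda\le384m^8,\qquad m=O\big(d^2\log(2d(1+\Lambda))\big).$$
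Using $\log q\le16q^{1/16}$, we get $\Lambda=O\big(d^{16}\sqrt{d(1+\Lambda)}\big)$. Thus $\Lambda=O(d^{33})$ and $m=O(d^2\log 2d)$. Both claims follow. ∎

### 3.3 Resolvents are bounded

For $k\ge1$, put $G_k(v)=\big(I-N_v/(\pi^2k^2)\big)^{-1}$.

**Lemma 6.** If $u$ is within $\|\cdot\|$-distance $L_0^{-3}$ of $S$, then $\|G_k(u)\|\le2L_0^2$ for all $k$, and $\|H(N_u)\|\le3L_0^3$.

*Proof.* First let $v\in S$, and put $E_n=I-H(N_{v/n})$. Since $v/n\in S$, Lemma 5 gives $\|E_n\|\le L_0$.

The Taylor coefficients of $1-H$ are nonnegative and sum to $1-\cot1<1$. So for $n>L_0$ we also have $\|E_n\|\le\|N_v\|/n^2\le L_0/n^2$. Therefore $\sum_n\|E_n\|\le L_0^2+1$.

The partial fraction expansion of the cotangent reads
$$E_n=2\sum_{j\ge1}(G_{nj}(v)-I).$$
Since $G_n(v)-I=O(n^{-2})$, Möbius inversion is justified by absolute convergence. With $\mu$ the Möbius function, it gives
$$G_k(v)-I=\tfrac12\sum_{j\ge1}\mu(j)E_{kj}.$$
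Thus $\|G_k(v)\|\le1+(L_0^2+1)/2\le L_0^2$.

Now let $\|u-v\|\le L_0^{-3}$. Then $\|N_u-N_v\|\le3L_0^{-2}$. Since $3/\pi^2<1/2$, a Neumann series gives $\|G_k(u)\|\le2L_0^2$. Finally,
$$H(N_u)=I-\sum_k\frac2{\pi^2k^2}N_uG_k(u)$$
has norm at most $1+\frac13\cdot4L_0\cdot2L_0^2\le3L_0^3$. ∎

### 3.4 The Hessian of a logarithm

**Lemma 7.** Let $|u|\le\iota$, $y=\exp_xu$ and $h=\langle g,\log_y(\cdot)\rangle$. For $w\in T_x\mathcal M$, put $w_k=G_k(u)w$. Then
$$\operatorname{Hess}_xh(w,w)=\Big\langle\nabla h(x),\ \sum_{k\ge1}\frac4{\pi^2k^2}R(u,w_k)w_k\Big\rangle .$$

*Proof.* Let $t\mapsto\Psi(s,t)$, $0\le t\le1$, be the geodesic from $y$ to $\exp_xsw$. At $s=0$, put
$$T=\partial_t\Psi,\qquad J=\partial_s\Psi,\qquad V=\nabla_s\partial_s\Psi.$$
Transport these fields to $x$, and write a prime for $\nabla_t$. Then $T=-u$, $J(0)=0$, $J(1)=w$ and $V(0)=V(1)=0$. Also,
$$\langle\nabla h(x),w\rangle=\langle Pg,J'(0)\rangle,\qquad\operatorname{Hess}_xh(w,w)=\langle Pg,V'(0)\rangle .$$

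Let $N=N_u$ and $\operatorname{sn}(t)=\sin(t\sqrt N)/\sqrt N$. Then $J(t)=\operatorname{sn}(t)\operatorname{sn}(1)^{-1}w$. It follows that
$$\operatorname{Hess}_xh(w,w)=\langle\nabla h(x),\operatorname{sn}(1)V'(0)\rangle.$$

Differentiate the Jacobi equation in $s$, using $\nabla R=0$. The result is
$$V''+NV+R(J',T)J+R(J,J')T+3R(J,T)J'=0 .$$
By the Bianchi identity this is $V''+NV=-4R(J,T)J'$. Multiplying by $\operatorname{sn}(1-t)$ and integrating by parts gives
$$\operatorname{sn}(1)V'(0)=4\int_0^1\operatorname{sn}(1-t)\,R(J,T)J'\,dt. \tag{10}$$

To evaluate this, let $X=\operatorname{ad}T$. Then $N=-X^2$ on $\mathfrak p$, and $R(J,T)J'=[XJ,J']$. The spectral radius of $X$ is less than $1$, so all functions of operators below are given by convergent power series.

On $\mathfrak g\otimes\mathfrak g$, put $\alpha=X\otimes I$ and $\beta=I\otimes X$, and let $\operatorname{br}(a\otimes b)=[a,b]$. Since $X$ is a derivation, $X\circ\operatorname{br}=\operatorname{br}\circ(\alpha+\beta)$. Thus (10) equals $\operatorname{br}\big(\phi(\alpha,\beta)(w\otimes w)\big)$, where
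$$\phi(\alpha,\beta)=\frac{4\alpha\beta}{\sinh\alpha\sinh\beta}\int_0^1\frac{\sinh((1-t)(\alpha+\beta))}{\alpha+\beta}\sinh(t\alpha)\cosh(t\beta)\,dt .$$

The bracket is antisymmetric, so we may replace $\phi$ by its antisymmetric part. This replaces $\sinh(t\alpha)\cosh(t\beta)$ by $\frac12\sinh(t(\alpha-\beta))$. Using
$$\int_0^1\sinh((1-t)p)\sinh(tq)\,dt=\frac{q\sinh p-p\sinh q}{p^2-q^2},$$
we find that the antisymmetric part is
$$\frac{\alpha\coth\alpha-\beta\coth\beta}{\alpha+\beta}=\sum_{k\ge1}\frac2{\pi^2k^2}\,\frac{\alpha-\beta}{\big(1+\frac{\alpha^2}{\pi^2k^2}\big)\big(1+\frac{\beta^2}{\pi^2k^2}\big)} .$$
The $k$th term contributes
$$\frac2{\pi^2k^2}\big([Xw_k,w_k]-[w_k,Xw_k]\big)=\frac4{\pi^2k^2}R(u,w_k)w_k.\qquad∎$$

### 3.5 Proof of Proposition 4

Take $L=6L_0^6$ and put $u(t)=Z(tw,u)$. By (7) and Lemma 6, $\|u'(t)\|\le3L_0^3$ as long as $u(t)$ is within $L_0^{-3}$ of $S$. Since $1/L+3L_0^3/L<L_0^{-3}$, this remains true throughout $[0,1/L]$. This proves (4).

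Let $\xi(t)$ be $\nabla h(\exp_xtw)$, transported to $x$. Apply the polarized form of Lemma 7 at $\exp_xtw$. Since $R$ is parallel, Lemmas 5 and 6 give
$$\|\xi'(t)\|_*\le\tfrac23\cdot L_0\cdot2\cdot(2L_0^2)^2\,\|\xi(t)\|_*\le6L_0^5\|\xi(t)\|_* .$$
By Grönwall's inequality, $\|\xi(t)\|_*\le2\|\xi(0)\|_*$ on $[0,1/L]$. So the second derivative of $h(\exp_xtw)$ is at most $12L_0^5\|\xi(0)\|_*$ in absolute value. Taylor's theorem gives (5). ∎

## 4. Proof of Theorem 1

Set
$$\kappa=64d^2L,\qquad\Theta=24d^2\kappa,\qquad\gamma=\frac1{4d^2\kappa},\qquad\delta=\frac\gamma L .$$

The algorithm runs in phases. Its state consists of a point $x\in D$, a level $\lambda>f(x)$, and a linear map $A:\mathbb R^d\to T_x\mathcal M$. Put
$$\Omega=\{p\in D\cap B(x,\rho):f(p)\le\lambda\}.$$
This set is compact and g-convex, contains $x$, and has nonempty interior. Define $S$, $W$ and the norms as in Section 3. Membership in $S$ can be tested with at most one query. The algorithm does not know $W$, but it maintains the invariant
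$$W\subset A\mathbb B\subset\Theta W. \tag{11}$$

Initially $x=x_0$, $\lambda=f(x_0)+M\rho$ and $A=\rho I$. Then $W=\rho\mathbb B$, so (11) holds. Also $\lambda-f^*\le2Mr$.

For $y=\exp_xu$, let $g$ be the queried subgradient if $y\in D$, and let $g=\nu(y)$ otherwise. Put $h_y=\langle g,\log_y(\cdot)\rangle$. This function vanishes at $y$ and is affine along the geodesic through $x$ and $y$. Hence
$$h_y(x)=-\langle\nabla h_y(x),u\rangle. \tag{12}$$

### 4.1 Exact linear cuts

By John's theorem [8], there are a point $b$ and a centred ellipsoid $E_J$ with
$$b+E_J\subset\operatorname{conv}S\subset b+dE_J.$$
As $0\in S$, we have $W\subset2dE_J$. Thus $b+W/(2d)\subset\operatorname{conv}S$.

Put $t=1/(8dL)$ and define
$$Y=tb+W/\kappa\ \subset\ t\operatorname{conv}S .$$
The convex body $Y$ is fixed during the phase and is used only in the analysis.

**Lemma 8.** Given $z\notin S$ and a number $U\ge\max(1,\|z\|)$, one can compute $a\ne0$ such that
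$$\langle a,p-z\rangle\le0\qquad\text{for all }p\in Y.$$
This takes $O(\log(UL))$ queries and $d^{O(1)}\log(UL)$ operations.

*Proof.* If $|z|>\rho$, take $a=z$. Otherwise bisect the segment $[0,z]$, keeping one endpoint in $S$ and one outside. After $\lceil\log_2(UL)\rceil$ steps we have a point $u=\theta z\notin S$, with $0<\theta\le1$, within $\|\cdot\|$-distance $1/L$ of $S$.

Put $y=\exp_xu$ and $\xi=\nabla h_y(x)$. Either $y\notin D$ or $f(y)>\lambda$. By (3) or the subgradient inequality, $h_y<0$ on $\Omega$. In particular, (12) gives $\langle\xi,u\rangle>0$.

For $w\in S$ we have $\exp_xtw\in\Omega$. So (5) and (12) give
$$\langle\xi,tw-u\rangle\le Lt^2\|\xi\|_*=\|\xi\|_*/\kappa .$$
This inequality is affine in $w$, so it holds on $\operatorname{conv}S$. Maximize over $b+W/(2d)$, noting that $t/(2d)=4/\kappa$. We get $\langle\xi,tb-u\rangle\le-3\|\xi\|_*/\kappa$. Therefore
$$\langle\xi,p-u\rangle\le-2\|\xi\|_*/\kappa\qquad(p\in Y). \tag{13}$$

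We approximate $\xi$ by finite differences. Choose an orthonormal basis $e_1,\dots,e_d$ with $Ae_1$ parallel to $z$. Put $w_i=Ae_i/\Theta\in W$ and $\tau=1/(2\kappa\Theta dL)$. Define $a$ by
$$\langle a,w_i\rangle=\frac{h_y(\exp_x\tau w_i)-h_y(x)}\tau .$$
By (11), every element of $W$ is a combination of the $w_i$ whose coefficients have total absolute value at most $\Theta d$. Thus (5) gives $\|a-\xi\|_*\le\|\xi\|_*/(2\kappa)$.

For $p\in Y$ we have $\|p-u\|\le3$, so (13) gives $\langle a,p-u\rangle<0$. The finite difference in direction $w_1$ is exact, because $h_y$ is affine along that geodesic. Hence $\langle a,u\rangle=\langle\xi,u\rangle>0$, and
$$\langle a,p\rangle<\langle a,u\rangle\le\langle a,z\rangle.\qquad∎$$

### 4.2 The Euclidean part of a phase

We run the shallow-cut ellipsoid method of Yudin and Nemirovski (see [5]) in $T_x\mathcal M$, starting from $A\mathbb B$. Given the current ellipsoid $E=c+\hat A\mathbb B$, test the $2d$ points
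$$c\pm\hat Ae_i/(2d).$$
If all lie in $S$, stop. Otherwise apply Lemma 8 to one that does not. This gives
$$Y\subset\{p:\langle a,p-c\rangle\le|\hat A^Ta|/(2d)\}.$$

Choose affine coordinates in which $E=\mathbb B$ and this halfspace is $p_1\le1/(2d)$. Their intersection lies in the ellipsoid with centre $-e_1/(2d+2)$, first semiaxis $1-1/(2d+2)$, and other semiaxes $\sqrt{(4d^2-1)/(4d^2-4)}$. Replace $E$ by this ellipsoid. The logarithm of the volume changes by at most
$$-\frac1{2(d+1)}+\frac{3(d-1)}{8(d^2-1)}=-\frac1{8(d+1)} .$$

Every ellipsoid contains $Y$, whose volume is $\kappa^{-d}\operatorname{vol}W$. By (11), there are at most
$$n_0=\lceil8d(d+1)\log(\kappa\Theta)\rceil$$
updates. Each new ellipsoid lies in $c+2(E-c)$, so an inclusion $E\subset sW$ is followed by $E\subset3sW$. We may therefore use $U=3^{n_0}\Theta$ in every call to Lemma 8. Since $\log U=d^{O(1)}$, the whole run takes $d^{O(1)}$ queries and operations.

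At termination, $Y\subset E$ and all test points lie in $S$. Taking averages and differences gives
$$c\in W,\qquad W/\kappa\subset\hat A\mathbb B\subset2d^2W. \tag{14}$$

### 4.3 Re-centring

The next state is
$$x'=\exp_x(\delta c),\qquad\lambda'=\tfrac12\big(\lambda+f(x')\big),\qquad A'=3\kappa\,P_{x\to x'}\hat A .$$

**Lemma 9.** We have $x'\in D$ and
$$\lambda-f(x')\ge\frac{\gamma\delta\rho}{8r}(\lambda-f^*)>0 .$$

*Proof.* Put $h=h_{x'}$ and $\xi=\nabla h(x)$. The vector $\delta c$ is within $1/L$ of $0\in S$. By (5) and (12),
$$|h(\exp_x\delta v)-\delta\langle\xi,v-c\rangle|\le\delta\gamma\|\xi\|_*\qquad(v\in S). \tag{15}$$

By (14), $\|\xi\|_*\le\kappa\sqrt d\,\max_i|\langle\xi,\hat Ae_i\rangle|$. So one of the final test points $v$ satisfies $\langle\xi,v-c\rangle\ge2\gamma\|\xi\|_*$. By (15), the point $p=\exp_x\delta v\in\Omega$ has $h(p)\ge\delta\gamma\|\xi\|_*\ge0$.

If $x'\notin D$, this contradicts (3). Thus $x'\in D$, and the subgradient inequality gives
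$$\lambda-f(x')\ge\delta\gamma\|\xi\|_*. \tag{16}$$

Now let $x^*$ be a minimizer. Put $\theta=\rho/(2r)$, $v=\theta\log_xx^*\in S$ and $q=\exp_x\delta v$. Convexity gives $f(q)\le\lambda-\delta\theta(\lambda-f^*)$. By (15),
$$f(x')\le f(q)-h(q)\le f(q)+3\delta\|\xi\|_*.$$
Combining these inequalities with (16),
$$\delta\theta(\lambda-f^*)\le(1+3/\gamma)(\lambda-f(x'))\le(4/\gamma)(\lambda-f(x')).\qquad∎$$

In particular, $\lambda'>f(x')$.

**Lemma 10.** The new state satisfies (11).

*Proof.* Identify $T_{x'}\mathcal M$ with $T_x\mathcal M$ by parallel transport. Let $\Omega',S',W'$ belong to the new state.

Let $v\in S$ and $v'=Z(\delta c,v)$. By (4), $\|v'-v\|\le\gamma\le1/2$. The midpoint of $x'$ and $\exp_xv$ lies in $D\cap B(x',\rho)$ and has value at most $\lambda'$. Thus $v'/2\in S'$. It follows that $W\subset2W'+\frac12W$. Comparing support functions gives $W\subset4W'$.

Conversely, let
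$$\Omega^+=\{p\in D\cap B(x,2\rho):f(p)\le\lambda\},$$
and let $W^+$ be its symmetric hull in $T_x\mathcal M$. Then $\Omega'\subset\Omega^+$. Taking midpoints with $x$ shows that $W\subset W^+\subset2W$. Applying (4) to $\Omega^+$ gives $S'\subset\frac32W^+$. Hence $W'\subset3W$.

Together with (14),
$$W'\subset3W\subset3\kappa\hat A\mathbb B\subset6\kappa d^2W\subset24\kappa d^2W'=\Theta W'.\qquad∎$$

By Lemma 9, each phase multiplies $\lambda-f^*$ by at most $1-\gamma\delta\rho/(16r)$. Since $f(x)<\lambda$ always holds, $x$ is an $\epsilon$-solution after
$$\Big\lceil\frac{16r}{\gamma\delta\rho}\log\frac2\epsilon\Big\rceil\le\zeta\,d^{O(1)}\ell$$
phases. Each phase makes at least one query and takes $d^{O(1)}$ queries and operations. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

We now drop the symmetry assumption. By (2), a chart of radius $s$ displaces cuts by $O(s^3)$. This error is harmless if the cuts have depth of order $s^3$. We obtain such cuts recursively, by minimizing over balls of radius $s^3$.

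Rescale the metric so that $\iota=1$. Then $K\le10^{-10}$ and $10^5\le r\le10^5\zeta$. Put
$$s_0=10^{-3},\qquad s_{k+1}=s_k^3.$$
Let $n\ge1$ be the least integer with $10^{-3^{n-1}}\le\epsilon$. Then $n\le2+\log_3\ell$. Define tolerances by
$$\epsilon_n=3Ms_n,\qquad\epsilon_k=\frac{\epsilon_{k+1}}{\tau_k},\qquad\tau_k=\frac{s_k^2}{100s_{k-1}^2}\quad(1\le k<n).$$
The product telescopes. Since $s_{n-1}=10^{-3^n}$,
$$\epsilon_1=3Ms_0^2\,100^{n-1}s_{n-1}\le\epsilon Ms_0/4. \tag{17}$$

We construct two families of procedures with the following guarantees.

**$\mathrm{Min}_k(x)$, for $0\le k<n$ and $\operatorname{dist}(x,D)\le s_k$.** It returns $y\in D\cap B(x,s_k+2s_{k+1})$ with
$$f(y)\le\min_{D\cap B(x,s_k)}f+\epsilon_{k+1}.$$

**$\mathrm{Cut}_k(z)$, for $1\le k\le n$.** It returns a unit vector $\nu\in T_z\mathcal M$, together with either a point $y\in D\cap B(z,2s_k)$ or the symbol $y=\varnothing$, where $f(\varnothing)=+\infty$. Every $p\in D\cap B(z,2s_{k-1})$ with $f(p)<f(y)-\epsilon_k$ satisfies
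$$\langle\nu,\log_zp\rangle\le-s_k/2. \tag{18}$$

If $\operatorname{dist}(z,D)>s_k$, then $\mathrm{Cut}_k(z)$ returns $\nu(z)$ and $\varnothing$. This is correct by (3). In constructing $\mathrm{Cut}_k$ we may therefore assume $\operatorname{dist}(z,D)\le s_k$.

### The procedure $\mathrm{Cut}_n$

Move from $z$ towards $x_0$ by distance $\min(2s_n,\operatorname{dist}(z,x_0))$. The resulting point $y$ is interior to $D$, so its subgradient satisfies $|g|\le M$.

If $g=0$, the requirement is vacuous and any $\nu$ will do. Otherwise return $y$ and $\nu=P_{y\to z}g/|g|$. For $p$ as in (18), the subgradient inequality gives $\langle\nu,P_{y\to z}\log_yp\rangle\le-3s_n$. By (2),
$$\langle\nu,\log_zp\rangle\le-3s_n+2.02s_n\le-s_n/2 .$$

### From $\mathrm{Cut}_{k+1}$ to $\mathrm{Min}_k$

Run the central-cut ellipsoid method in $T_x\mathcal M$, starting from $s_k\mathbb B$. At a centre $v$, proceed as follows.

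- If $|v|>s_k$, cut with normal $v$.
- Otherwise call $\mathrm{Cut}_{k+1}(\exp_xv)$, and cut with the returned normal transported to $x$.

Each step multiplies the volume by at most $e^{-1/(2d+2)}$ [5]. Stop after
$$1+\lceil2d(d+1)\log(8s_k^{-2})\rceil=O(d^2\ell)$$
steps. The volume is then smaller than that of a ball of radius $s_{k+1}/8$. Return the best point $y$ received.

To prove correctness, let $p$ minimize $f$ on $D\cap B(x,s_k)$. Suppose every received $y$ has $f(y)>f(p)+\epsilon_{k+1}$. At each call, (18) and (2) give
$$\langle P\nu,\log_xp-v\rangle\le-s_{k+1}/2+4Ks_k^3\le-s_{k+1}/4 .$$
So no point of $s_k\mathbb B$ within $s_{k+1}/4$ of $\log_xp$ is ever cut off. These points contain a ball of radius $s_{k+1}/8$, contradicting the volume bound.

### From $\mathrm{Min}_k$ to $\mathrm{Cut}_k$, for $1\le k<n$

Write $s=s_k$, $\sigma=s_{k-1}$ and $\tau=\tau_k$. Compute $y=\mathrm{Min}_k(z)$ and $v=\log_zy$. Return $y$ and $\nu=-v/|v|$, or any unit vector if $v=0$.

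Let $p$ be as in (18), and put
$$w=P_{y\to z}\log_yp,\qquad q=\exp_y(\tau\log_yp).$$
Then $|v|^2\le s^2+5s^4$ and $|w|\le3\sigma$. By convexity, $q\in D$ and $f(q)<f(y)-\epsilon_{k+1}$. The guarantee of $\mathrm{Min}_k$ therefore forces $\operatorname{dist}(z,q)>s$. In particular,
$$|v|\ge s-3\tau\sigma\ge0.99s.$$

By (1),
$$s^2<\operatorname{dist}(z,q)^2\le|v|^2+2\tau\langle v,w\rangle+2\tau^2|w|^2 .$$
It follows that
$$\langle v,w\rangle\ge-\frac{5s^4}{2\tau}-9\tau\sigma^2=-(250\sigma^2+0.09)s^2\ge-\frac{s^2}{10}.$$
Finally, (2) gives $|\log_zp-v-w|\le0.01|v|$. Hence
$$\langle\nu,\log_zp\rangle\le-0.99|v|+\frac{s^2}{10|v|}\le-\frac s2,$$
which is (18).

### The outer iteration

As in [3], minimize repeatedly over small balls. Starting at $x_0$, put $x_{j+1}=\mathrm{Min}_0(x_j)$. Convexity along the geodesic from $x_j$ to a minimizer gives
$$f(x_{j+1})-f^*\le\Big(1-\frac{s_0}{2r}\Big)(f(x_j)-f^*)+\epsilon_1 .$$
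By (17),
$$f(x_j)-f^*\le Mr\,e^{-js_0/(2r)}+\epsilon Mr/2.$$
So $O(\zeta\ell)$ outer steps suffice.

The recursion has depth $n\le2+\log_3\ell$. Each call to a procedure $\mathrm{Min}_k$ makes $O(d^2\ell)$ ellipsoid steps. Each step costs $O(d^2)$ operations and at most one recursive call. The total cost is therefore at most $\zeta(Cd^2\ell)^{4+\log_3\ell}$. ∎
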